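# Reed–Muller codes achieve capacity at rates tending to zero and to one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Reed–Muller code $\mathrm{RM}(m,d)$ achieves capacity, in the multiplicative sense of Abbe, Shpilka and Wigderson, on every binary memoryless symmetric channel whenever $1\le d\le m-m^{4/5}-1$. For erasures this settles the problem for all degrees. The erasure case is related to Altman's argument for the linear independence of random Veronese vectors.

## 1. Introduction

Put $V=\mathbb F_2^m$, $N=2^m$, $D=D(m,r)=\sum_{s\le r}\binom ms$ and $R=R(m,r)=D/N$. The *Veronese map* $\phi:V\to\mathbb F_2^D$ lists the values of the multilinear monomials of degree at most $r$. The matrix with columns $\phi(x)$ generates $\mathrm{RM}(m,r)$, which has rate $R$ and minimum distance $2^{m-r}$. It is also a parity-check matrix for $\mathrm{RM}(m,m-r-1)$, which has rate $1-R$.

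A binary memoryless symmetric (BMS) channel flips each bit with a probability that is drawn independently for each bit and revealed to the receiver. Examples are the erasure channel (BEC), the binary symmetric channel (BSC) and the Gaussian channel. Write $C(W)$ for the capacity of $W$.

Following [ASW], a low-rate code *achieves capacity* if it can be decoded whenever $C(W)\ge(1+\varepsilon)R$. For a high-rate code the condition is $1-C(W)\le(1-\varepsilon)R$. Whether Reed–Muller codes do this over the whole range of degrees is an open problem; see [ASW], [SS] and [BHSS, §1]. The best previous results known to me are as follows.

- **Low rate.** Abbe, Shpilka and Wigderson [ASW] treated $r=o(m)$. Sberlo and Shpilka [SS] reached $r\le m/50$ on the BEC and $r\le m/70$ on the BSC.
- **Constant rate**, $r=m/2\pm O(\sqrt m)$. Kudekar et al. [K+] treated the BEC. For all BMS channels, Reeves and Pfister [RP] proved vanishing bit error, and Abbe and Sandon [AS] proved vanishing block error.
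- **High rate, erasures.** [ASW] treated $r=o(\sqrt{m/\log m})$. Bhandari, Harsha, Saptharishi and Srinivasan [BHSS] reached $r\le\gamma_0m$ for a small constant $\gamma_0$. Anthony [An] recently sharpened their estimate for $r\le10^{-4}m$, and bounded the expected rank deficiency near $r=m/2$.
- **High rate, errors.** Capacity on the BSC was not known for any growing $r\le(1/2-\Omega(1))m$. For $r$ up to a small multiple of $m$, about $D(m,\lfloor (r-1)/2\rfloor)$ errors were known to be correctable [ASW, SSV, BHSS].

**Theorem 1.** *Fix $0<\varepsilon<1$. Let $m\to\infty$, and let $r$ and the BMS channel $W$ depend arbitrarily on $m$. The block error probability of maximum-likelihood (ML) decoding on $W$ tends to zero:*

*(a) for $\mathrm{RM}(m,r)$, if $1\le r\le m/2$ and $C(W)\ge(1+\varepsilon)R$;*

*(b) for $\mathrm{RM}(m,m-r-1)$, if $m^{4/5}\le r\le m/2$ and $1-C(W)\le(1-\varepsilon)R$.*

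**Corollary 2.** *Let $1\le r\le m/2$, and let $Z$ contain each point of $V$ independently with probability $p$. With probability $1-o(1)$, the vectors $\phi(Z)$ span $\mathbb F_2^D$ if $p\ge(1+\varepsilon)R$, and are linearly independent if $p\le(1-\varepsilon)R$.*

The corollary is Theorem 1 for the BEC, except that independence for $r<m^{4/5}$ is the result of [ASW, BHSS] quoted above.

Some lower bound on $r$ is necessary in (b). For $r=2$, any four errors lie in a codeword of weight eight, although capacity would allow about $m/2$ errors. I do not settle (b) on general channels for $3\le r<m^{4/5}$. A weaker bound for most of that range is given at the end of Section 2.

**Method.** Altman [Al, §3] obtained a lower bound for Szemerédi's theorem with random differences by showing that random Veronese vectors are independent. He exposes them one at a time, and shows that a subspace of less than nearly full dimension rarely contains a fresh one. A similar argument over $\mathbb F_2$ appears in [ASW].

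For large $r$ this worst-case bound is far too weak, because an affine subspace $U\subset V$ of small codimension has $\dim\operatorname{span}\phi(U)\ll D$. We use an analogous bound for distributions and entropy (Lemma 3), and then exploit these subspaces. Erasing a few of them costs $o(D)$ bits. Yet if a fresh Veronese vector is absorbed with probability even $e^{-3m}$, these erasures and a little extra noise raise that probability to $1-o(1)$. This contradicts the entropy bound and proves (b). Part (a) starts from the dual bound and amplifies it by a spectral argument.

Entropies are in bits, $h$ is the binary entropy function, and $m$ is large. Implied constants may depend on $\varepsilon$ unless called absolute. We use the standard inequalities in [BLM] freely. Affine bijections of $V$ act on the vectors $\phi(x)$ by invertible linear maps, and so preserve all the codes.

## 2. Basic bounds and the central range

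The first lemma is an entropy bound resembling Altman's span bound. If $T$ is uniform on a subspace, its left side is the probability that a random $\phi(x)$ lies in that subspace.

**Lemma 3.** *If a random vector $T\in\mathbb F_2^D$ has law $P$, then*
$$\mathbb E_{x\in V}\sum_s\min\big(P(s),P(s+\phi(x))\big)\le H(T)/D .$$

*Proof.* Choose $I\subset V$ such that $\phi(I)$ is a basis, and let $(T_x)_{x\in I}$ be the coordinates of $T$. Since $h(q)\ge2\min(q,1-q)$,
$$H(T)\ge\sum_{x\in I}H(T_x\mid T_{I\setminus x})\ge\sum_{x\in I}\sum_s\min\big(P(s),P(s+\phi(x))\big).$$
Now average over the translates of $I$, as in [RS]. ∎

Let $G_t$ be the Gaussian channel that sends $\sigma\in\{\pm1\}$ to $t\sigma+\sqrt t\,g$, with $g$ standard normal. The following comparison is standard; compare [Sa].

**Lemma 4.** *Suppose a linear code of dimension $k$ has block error $o(1/k)$ on the BSC of capacity $C$, or on $G_{2C\ln2}$. Then it has block error $o(1)$ on every BMS channel $W$ with $C(W)\ge C$.*

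*Proof.* For a single input $\sigma\in\{\pm1\}$ with any distribution, the mutual informations satisfy
$$I_W\ \ge\ I_{\mathrm{BSC}}\ \ge\ C\operatorname{Var}\sigma\ \ge\ I_{G_{2C\ln 2}}.\tag{1}$$
The first inequality follows from the convexity of $u\mapsto h(q*h^{-1}(u))$, where $*$ is binary convolution [WZ]. For the second, let $c(u)=1-h(\frac{1-u}2)$, a power series in $u^2$ with nonnegative coefficients and no constant term. If $c(u)=C$, then $I_{\mathrm{BSC}}=c(u)-c(u\,\mathbb E\sigma)\ge C\operatorname{Var}\sigma$. The third follows from $I_{G_t}\le\frac12\log_2(1+t\operatorname{Var}\sigma)$.

Replace the channel by $W$ one coordinate at a time, applying (1) conditionally on the other outputs. The conditional entropy of a uniform codeword does not increase. By Fano's inequality it starts at $o(1)$, and it bounds the ML error probability. ∎

The *extrinsic estimator* at $x$ guesses the most likely value of the bit at $x$ from the outputs on $V\setminus x$, breaking ties by a fair coin. Its conditional error probability depends only on the noise on $V\setminus x$. Write $\mu/2$ for its error probability, which is the same for all $x$.

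**Lemma 5.** *(i) For $\mathrm{RM}(m,r)$ on a BMS channel $W$, we have $\mu\le R/C(W)$.*

*(ii) For $\mathrm{RM}(m,m-r-1)$ on $\mathrm{BSC}(p)$, we have $\mu\le h(p)/R$.*

*Proof.* (i) Let $\sigma$ be a uniform codeword in $\pm1$ form, with output $Y$. By the chain rule and (1),
$$D\ge I(\sigma;Y)\ge\sum_xI(\sigma_x;Y_x\mid Y_{V\setminus x})\ge C(W)\sum_x\mathbb E\operatorname{Var}(\sigma_x\mid Y_{V\setminus x})\ge C(W)N\mu .$$

(ii) Let $z$ be the noise, and let $P^x$ be the law of $\sum_{y\ne x}z_y\phi(y)$. Then $\mu=\sum_s\min(P^x(s),P^x(s+\phi(x)))$. Adding the independent vector $z_x\phi(x)$ can only increase this overlap. Apply Lemma 3 to $T=\sum_yz_y\phi(y)$, whose entropy is at most $Nh(p)$. ∎

Decoding restrictions to subspaces is an idea of [RP, AS]. We analyse a vote over all subspaces with a tail bound of the type in [GLSS].

**Lemma 6.** *Suppose the extrinsic estimator for $\mathrm{RM}(m-L,d)$ errs with probability at most $\frac12-\gamma$ on a BMS channel. Then, on that channel, each bit of $\mathrm{RM}(m,d)$ can be estimated with error probability at most $\exp(-2\gamma^22^L)$.*

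*Proof.* Run the estimator on each of the $n$ affine subspaces $U\ni x$ of codimension $L$. Take a majority vote, counting a tie as half a vote each way. Let $a_U\in\{0,\frac12,1\}$ be the wrong vote cast by $U$. It depends only on the noise on $U\setminus x$.

Finner's inequality [Fi] states that $\mathbb E\prod F_U^{c_U}\le\prod(\mathbb EF_U)^{c_U}$ for nonnegative functions of independent variables. It requires that, for each variable, the weights $c_U\ge0$ of the functions depending on it sum to at most $1$. Each $y\ne x$ lies in at most $2^{-L}n$ of our subspaces, so we may take $c_U=2^L/n$. With Hoeffding's lemma this gives, for $\theta>0$,
$$\mathbb E\exp\Big(\frac{2^L\theta}n\sum_Ua_U\Big)\le\exp\Big(2^L\big(\theta(\tfrac12-\gamma)+\theta^2/8\big)\Big).$$
Apply Markov's inequality with $\theta=4\gamma$. ∎

Suppose that $\nu\ge\ln^{-2}m$ is small, $(\frac12-\nu)m\le r\le m/2$ and $L\le1/\nu$. Then, with an absolute constant,
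$$R(m-L,r),\ R(m-L,r-L)=(1+O(\nu L))R.\tag2$$
Indeed, both quantities lie between $R(m,r-L)$ and $R(m,r+L)$. For $|s-r|\le L$, the $\lceil1/\nu\rceil$ binomial coefficients preceding $\binom m{s+1}$ are within a constant factor of it. Hence $R(m,s+1)/R(m,s)=1+O(\nu)$.

**Proof of Theorem 1 for $r\ge(\frac12-\ln^{-2}m)m$.** Take $L=\lceil2\log_2m\rceil$. By Lemma 4 we may assume that the channel is a BSC. The restricted codes are $\mathrm{RM}(m-L,r)$ in (a) and the dual of $\mathrm{RM}(m-L,r-L)$ in (b). By (2) and Lemma 5, they have $\mu\le1-\Omega(1)$. Lemma 6 and a union bound give block error $e^{-\Omega(m^2)}$. ∎

For any $r\ge L$, the same argument decodes $\mathrm{RM}(m,m-r-1)$ whenever $1-C(W)\le\frac12R(m-L,r-L)$. This is within a factor $2^{O(\log^2m)}$ of the bound in (b).

From now on $r\le(\frac12-\ln^{-2}m)m$. By Hoeffding's inequality,
$$R\le\exp(-2m/\ln^4m).\tag3$$

## 3. Low rates

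Put $t_a=(1+a\varepsilon/3)\,2R\ln2$ for $a=0,1,2,3$. By Lemma 4 it suffices to prove that $\mathrm{RM}(m,r)$ has block error $o(1/D)$ on $G_{t_3}$. Fix a sufficiently small $\alpha=\alpha(\varepsilon)>0$, and set
$$\nu=\min(\alpha,\tfrac12-r/m),\qquad \ell_0=\lceil\nu^{-2}\rceil .$$

**Proposition 7.** *For some $t\in[t_1,t_2]$, there is an estimator on $G_t$ which, with probability $\Omega(1)$, gets at most $2^{-\ell_0-1}N$ bits wrong.*

*Proof.* First suppose $r\ge(\frac12-\alpha)m$. Take $t=t_1$ and $L=\lfloor\nu^{-1/2}\rfloor$. Since $t\to0$, the capacity of $G_t$ is $(1-o(1))t/(2\ln2)$. By (2) and Lemma 5(i), $\mathrm{RM}(m-L,r)$ has $\mu\le1-\varepsilon/10$. Lemma 6 gives bit error at most $\exp(-\varepsilon^22^L/200)\le2^{-\ell_0-2}$, and Markov's inequality finishes this case.

Now suppose $r<(\frac12-\alpha)m$, so that $\ell_0$ is a constant.

*Step 1: choice of $t$.* Let $M=\mathbb E[\sigma\mid Y]$, $K=\operatorname{Cov}(\sigma\mid Y)$ and $q(t)=\mathbb EM_x^2=\mathbb E\sigma_xM_x$. The standard identities for the Gaussian channel [GSV, PP] read
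$$\ln 2\cdot\frac d{dt}I(\sigma;Y)=\frac N2(1-q(t)),\qquad Nq'(t)=\mathbb E\operatorname{tr}K^2 .$$
Since $q$ increases and $I(\sigma;Y)\le D$, we get $t_1(1-q(t_1))\le t_0$. Hence $q(t_1)\ge\varepsilon/4$. Choose $t\in[t_1,t_2]$ with $q'(t)\le1/(t_2-t_1)$.

By symmetry we may take $\sigma$ to be the all-ones word and regard $M$ as a function of the noise $g\in\mathbb R^V$. Its Jacobian is $\sqrt tK$, so
$$\mathbb EM_x\ge\varepsilon/4,\qquad\sum_x\mathbb E|\nabla M_x|^2=tNq'(t)=O(N).\tag4$$
Let $\bar M=N^{-1}\sum_xM_x$. We will prove that
$$\mathbb E\sum_x(M_x-\bar M)^2=o(N).\tag5$$
This suffices. By (4), $\bar M\ge\varepsilon/8$ with probability at least $\varepsilon/8$. So, with probability $\Omega(1)$, the sign of $M_x$ is wrong for only $o(N)$ points $x$.

*Step 2: Hermite expansion.* Define
$$\kappa_d(y_0,\dots,y_d)=\mathbb E\,\partial_{y_1}\cdots\partial_{y_d}M_{y_0}.$$
The degree-$d$ Hermite component of $M$ has squared norm $\|\kappa_d\|_2^2/d!\le N$. By (4), the degrees above $d_0$ contribute $O(N/d_0)$ in total. Let $\Pi$ subtract the average over $y_0$. To prove (5), it is enough to show that $\|\Pi\kappa_d\|_2=o(\sqrt N)$ for each fixed $d$.

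For a linear space $\mathcal R$ of even-weight vectors in $\mathbb F_2^{\{0,\dots,d\}}$, put
$$X_{\mathcal R}=\Big\{y\in V^{d+1}:\sum_ic_iy_i=0\text{ for all }c\in\mathcal R\Big\},\qquad u_{\mathcal R}=|X_{\mathcal R}|^{-1/2}1_{X_{\mathcal R}} .$$
The affine orbit of a tuple is determined by the even-weight relations it satisfies. Hence the $u_{\mathcal R}$ span the affine-invariant functions, which include $\kappa_d$. Since $|X_{\mathcal R}|=N^{d+1-\dim\mathcal R}$, distinct $u_{\mathcal R}$ have inner product at most $N^{-1/2}$. Therefore
$$\kappa_d=\sum_{\mathcal R}\big(\langle\kappa_d,u_{\mathcal R}\rangle+O_d(1)\big)u_{\mathcal R}.$$
If $c_0=0$ for all $c\in\mathcal R$, then $\Pi u_{\mathcal R}=0$. It remains to prove $\langle\kappa_d,u_{\mathcal R}\rangle=o(\sqrt N)$ for the other $\mathcal R$.

*Step 3: flattenings.* Choose $c\in\mathcal R$ of least weight subject to $c_0=1$. Relabel $1,\dots,d$ so that $c_1=1$. For any $A\subset\{0,\dots,d\}$ with $0\in A$ and $1\notin A$, view $u_{\mathcal R}$ as a matrix with rows $y_A$ and columns $y_{A^c}$.

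Its nonzero entries form equal constant blocks on disjoint rows and columns. The blocks are the cosets in $X_{\mathcal R}$ of the sum of its subspaces supported on $A$ and on $A^c$. Since $X_{\mathcal R}=(\mathcal R^\perp)^m$, their number is a power of $N$. If there were only one, then $\mathcal R$ would split across $A$ and $A^c$. The restriction of $c$ to $A$ would then contradict minimality. So every such matrix has operator norm at most $N^{-1/2}$.

*Step 4: the trace bound.* Write $g=(g^{(2)}+\dots+g^{(d)})/\sqrt{d-1}$ with independent standard Gaussian vectors, and set
$$J_{y_0y_1}=\sum_{y_2,\dots,y_d}u_{\mathcal R}(y)\,g^{(2)}_{y_2}\cdots g^{(d)}_{y_d}.$$
For $d=1$, simply put $J=u_{\mathcal R}$.

For $n_1\times n_2$ matrices $B_y$, [Tr, Theorem 4.1.1] gives
$$\mathbb E\Big\|\sum_yg_yB_y\Big\|\le\sqrt{2\ln(n_1+n_2)}\,\max\Big(\Big\|\sum B_yB_y^T\Big\|,\Big\|\sum B_y^TB_y\Big\|\Big)^{1/2}.$$
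The two square roots are the norms of the matrices obtained by adjoining $y$ to the column index or to the row index. Apply this $d-1$ times, bounding each maximum by a sum. Step 3 then gives $\mathbb E\|J\|=O_d(m^{d/2}N^{-1/2})$.

Finally, $K$ is positive semidefinite with trace at most $N$. Integrating by parts once in each $g^{(i)}$ and using (3),
$$|\langle\kappa_d,u_{\mathcal R}\rangle|=O_d(\sqrt t)\,|\mathbb E\operatorname{tr}(KJ)|\le O_d(\sqrt t)\,N\,\mathbb E\|J\|=O_d(m^{d/2}\sqrt{tN})=o(\sqrt N).\qquad∎$$

**Proof of Theorem 1(a).** By [SS, Theorem 1.2], for $r\le m/2$ the number of codewords of weight at most $2^{-\ell}N$ is at most
$$\exp\big(O(m^4+\ell(r/m)^{\ell-1}D)\big),$$
with an absolute constant. Also $2^{-r}D=\Omega(m^{\min(r,5)})$, by the log-concavity of $2^{-r}\binom mr$.

Take $t$ from Proposition 7, so that $tN\ge D$. A codeword at distance $w$ from the transmitted one is more likely than it with probability at most $e^{-tw/2}$. For $\ell\ge\ell_0$, the quantity $\ell(2r/m)^{\ell-1}\le\ell(1-2\nu)^{\ell-1}$ is as small as we wish, by the choice of $\alpha$. So the probability that some codeword within distance $2^{-\ell_0}N$ is more likely than the transmitted one is at most
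$$\sum_{\ell=\ell_0}^r\exp\big(O(m^4)-2^{-\ell-3}D\big)=o(1).$$
Here the sum is empty unless $r\ge5$.

Now output the most likely codeword within distance $2^{-\ell_0-1}N$ of the estimate. This succeeds with probability $\Omega(1)$, and therefore so does ML decoding on $G_t$.

We finish with the threshold argument of Tillich and Zémor [TZ]. Identify codewords with their supports, and put
$$\Psi_t(g)=\max_{c\ne0}\ |c|^{-1/2}\Big(-\sum_{x\in c}g_x-\sqrt t\,|c|\Big).$$
ML decoding succeeds exactly when $\Psi_t<0$, up to a null event. The function $\Psi_t$ is $1$-Lipschitz, so Gaussian concentration gives $\mathbb E\Psi_t\le O(1)$. By the minimum distance, $\Psi_{t_3}\le\Psi_t-\Omega(\sqrt{2^{-r}D})$. Concentration now bounds the block error on $G_{t_3}$ by $\exp(-\Omega(2^{-r}D))=o(1/D)$. ∎

## 4. High rates

### 4.1. A sequence of degraded channels

Let $r\ge m^{4/5}$, and define $p_0\le\frac12$ by $h(p_0)=(1-\varepsilon)R$. Then $p_0\le R$. Since $D\ge2^r$, we also have $p_0N\ge m^2$. Set
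$$\Delta=\tfrac1{10}\ln(1/p_0)=m^{1-o(1)},\quad j=\lceil2m^{1/5}\ln m\rceil,\quad\delta=2^{-j},\quad\eta=m^{-1/2},\quad k=\lfloor m^{0.49}\rfloor .$$

For $n\ge r$, a uniform subset of $[n]$ of size at most $r$ has mean size at least $r/2$. Hence $D(n-1,r)\le(1-\frac r{2n})D(n,r)$. So every affine subspace $U$ of codimension $j$ satisfies
$$\dim\operatorname{span}\phi(U)=D(m-j,r)\le D/m.\tag6$$

We define *stages* $0\le i\le k+1$. Let $B_i$ be the set of points for which at least one of the first $i$ blocks of $j$ coordinates is zero, and put $V_i=V\setminus B_i$. Let $p_{i+1}=p_i+\eta p_i(1-2p_i)$. This is the noise rate after adding independent Bernoulli$(\eta p_i)$ noise, and $p_i=(1+o(1))p_0$ throughout.

At stage $i$, the set $B_i$ is erased and the noise $z$ is Bernoulli$(p_i)$ on $V_i$. Working modulo $\operatorname{span}\phi(B_i)$, put
$$S=\sum_{y\in V_i}z_y\phi(y),\qquad S^x=\sum_{y\in V_i\setminus x}z_y\phi(y),\qquad\Lambda_x=\frac{P^x(S^x+\phi(x))}{P^x(S^x)},$$
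where $P^x$ is the law of $S^x$. For real $t$ define
$$\mu_i(t)=\mathbb E\min(1,e^t\Lambda_x)=\sum_s\min\big(P^x(s),e^tP^x(s+\phi(x))\big).$$
This does not depend on $x\in V_i$, because the affine maps preserving $B_i$ are transitive on $V_i$. It increases with $t$. Substituting $s+\phi(x)$ for $s$ gives
$$\mu_i(-t)=e^{-t}\mu_i(t).\tag7$$

The extrinsic error probability on $\mathrm{BSC}(p_0)$ is $\mu_0(0)/2$. If $\mu_0(0)<e^{-3m}$, the block error is $o(1/N)$, and Lemma 4 gives Theorem 1(b). So **we assume that $\mu_0(0)\ge e^{-3m}$** and derive a contradiction for large $m$.

*The random subspace.* At stage $i$, let $U=\{y:Ay=u\}$ be independent of the noise. Here $u\in\mathbb F_2^j$ is uniform, and $A$ is uniform among $j\times m$ matrices whose last $m-ij$ columns have rank $j$. Then $B_i\cup U$ is always an affine image of $B_{i+1}$.

Put $v_y=1-\delta^{-1}1_U(y)$. Then $\mathbb Ev_y=0$ and $\mathbb Ev_y^2=\delta^{-1}-1$. For $y\ne y'$,
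$$\mathbb Ev_yv_{y'}=\begin{cases}-\dfrac{\delta^{-1}-1}{2^{m-ij}-1}&\text{if $y,y'$ agree in the first $ij$ coordinates,}\\[2mm]0&\text{otherwise.}\end{cases}\tag8$$
Consequently, for real numbers $a_y$,
$$\mathbb E\Big(\sum_ya_yv_y\Big)^2\le2\delta^{-1}\sum_ya_y^2.\tag9$$

*Passing to the next stage.* Fix $x\in V_i$ and condition $U$ on $x\notin U$. Let $z'$ be independent Bernoulli$(\eta p_i)$ noise. Let $\mathcal O$ consist of $U$ and the restriction of $z+z'$ to $V_i\setminus(U\cup\{x\})$. We claim that
$$\mu_{i+1}(t)\ge\mathbb E\min\big(1,e^t\,\mathbb E[\Lambda_x\mid\mathcal O]\big)\ge\mu_i(t).\tag{10}$$

Given $U$, the new syndrome $S'$, omitting $x$, is obtained from $S^x$ by a Markov kernel that commutes with translation by $\phi(x)$. So the new likelihood ratio is at least $\mathbb E[\Lambda_x\mid U,S']$. Since $(U,S')$ is a function of $\mathcal O$, Jensen's inequality gives (10). The same argument shows that erasing $U$ without adding $z'$ gives a value at most $\mu_{i+1}(t)$.

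The next lemma increases $\mu$ substantially at the price of raising $t$. The one after it brings $t$ back down.

### 4.2. Amplification

**Lemma 8.** *Let $i\le k$ and $t\ge-m$. Put $\mu=\mu_i(t)$ and $\mu'=\mu_{i+1}(t+\Delta)$. Then*
$$\ln(\mu'/\mu)\ge m^{0.04}\sqrt{\ln(1/\mu')}-1 .$$

*Proof.* Put $p=p_i$ and $\Gamma=\ln(\mu'/\mu)\ge0$. Since $\mu'\ge e^{-4m}$, we may assume $\Gamma\le m^{0.6}$. We use the setting of (10), with $z$ and $y$ restricted to $V_i\setminus x$.

Let $w=\min(1,e^t\Lambda_x)$, and let $\mathcal B$ be the event $\mathbb E[w\mid\mathcal O]\ge e^{-\Delta}$. By (10), $\Pr(\mathcal B)\le\mu'$ and $\mathbb E[w1_{\mathcal B^c}]\le e^{-\Delta}\mu'$. Define
$$\chi(z)=\Pr(\mathcal B^c\mid z)+e^{-\Delta}.$$
Then $\mathbb Ew=\mu$ and $\mathbb E[w\chi]\le2e^{\Gamma-\Delta}\mu$. Markov's inequality gives
$$\Pr(\chi\le e^{-\Delta/2})\ge\mu/2,\qquad\Pr(\chi\le c)\le\frac{\mu'}{1-c}\quad(0<c<1).\tag{11}$$

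Let $z^y$ be $z$ with coordinate $y$ flipped, and put $\rho_y=\chi(z^y)/\chi(z)$. Call $y$ *exceptional* for $z$ if $\rho_y\le\delta/8$. We need three facts.

**(A)** *For every $z$, we have $p\sum_y(\sqrt{\rho_y}-1)^2\le(\Delta+1)/\eta$.*

Write $\chi(z)=\mathbb E_{z'}\psi(z+z')$ with $e^{-\Delta}\le\psi\le2$. Tilt the law of $z'$ by the density $\psi(z+z')/\chi(z)\le2e^\Delta$. The resulting relative entropy is at most $\Delta+1$ nats. It is at least the sum of the relative entropies of the marginals. Comparing each of these with the Hellinger distance gives
$$\eta p\sum_y\Big(\sqrt{\chi_y/\chi(z)}-1\Big)^2\le\Delta+1,\qquad\text{where }\chi_y=\mathbb E[\psi(z+z')\mid z'_y=1].$$
Since $\chi(z^y)$ lies between $\chi(z)$ and $\chi_y$, (A) follows.

**(B)** *Every $z$ has at most $8e^\Delta$ exceptional points.*

Let $\omega(U)=\Pr(\mathcal B^c\mid z,U)$. Flipping a coordinate in $U$ does not change $\mathcal O$, so
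$$\mathbb E[\omega(U)1_U(y)]\le\chi(z^y).\tag{12}$$
Suppose the exceptional set $Y$ has size $n>0$. Then $\chi(z)\ge8e^{-\Delta}/\delta$. By (9) and Chebyshev's inequality, $\Pr(|U\cap Y|<\delta n/2)\le16/(\delta n)$, allowing a factor $2$ for the conditioning on $x\notin U$. Summing (12) over $Y$ gives
$$\chi(z)/2\le\mathbb E\omega\le\chi(z)/4+16/(\delta n).$$
Hence $n\le64/(\delta\chi(z))\le8e^\Delta$.

**(C)** *The probability that $\chi(z^y)\le\delta/2$ for some $y$ is at most $2\mu'/\delta$.*

By (8), $\Pr(y\in U\mid x\notin U)\ge\delta$. So (12) gives $\Pr(\mathcal B\mid z)\ge\delta/2$ for every such $z$.

We now apply a logarithmic Sobolev inequality. Put
$$\theta=e^{-\Delta/4},\qquad\tau=4(\Gamma+3\ln m)/\Delta,\qquad F=(\theta/\chi)^\tau,\qquad f=\max(F-1,0).$$
Note that $\tau j=o(1)$ and $F\le e^{o(\Delta)}$. By (11),
$$\mathbb Ef^2\ge m^6\mu'/8,\qquad \Pr(f>0)\le\mu'/(1-\theta).$$
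Write $\operatorname{Ent}X=\mathbb EX\ln X-\mathbb EX\ln\mathbb EX$. Jensen's inequality gives
$$\operatorname{Ent}f^2\ge\big(\ln(1/\mu')-2\theta\big)\,\mathbb Ef^2.\tag{13}$$

In the other direction, subadditivity of $\operatorname{Ent}$ gives
$$\operatorname{Ent}f^2\le2\,\mathbb E\sum_{y:z_y=0}\mathcal E\big(f(z),f(z^y)\big).$$
Here $\mathcal E(a,b)$ is $\operatorname{Ent}$ of the variable equal to $a^2$ with probability $1-p$ and to $b^2$ with probability $p$. We use two bounds on it.

- Always $\mathcal E(a,b)=O(p\ln\frac1p)(a-b)^2=O(pm)(a-b)^2$, by the two-point logarithmic Sobolev inequality [BLM, Theorem 5.2].
- If $b\le4a$, then $\mathcal E(a,b)\le25p(a-b)^2$, because $\operatorname{Ent}X\le\operatorname{Var}X/\mathbb EX$.

Only pairs $(z,y)$ with $\min(\chi(z),\chi(z^y))<\theta$ contribute. By (B), (C) and $p\le2e^{-10\Delta}$, the exceptional pairs contribute at most
$$O\big(\mu'\delta^{-1}\cdot e^\Delta\cdot pm\cdot e^{o(\Delta)}\big)\le\mu'\le8m^{-6}\,\mathbb Ef^2 .$$

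For a contributing pair that is not exceptional, we have $\chi(z)\le8\theta/\delta\le\frac12$ and $F(z^y)\le2F(z)$. Moreover,
$$|f(z^y)-f(z)|\le F(z)\,|\rho_y^{-\tau}-1|=O(\tau j)\,F(z)\,|\sqrt{\rho_y}-1| .$$
Put $\xi=\tau^2j^2\Delta/\eta$. By (A), the sum of $p(f(z^y)-f(z))^2$ over these $y$ is $O(\xi)F(z)^2$. There are two cases.

- If $F(z)\ge2$, then $F(z)\le2f(z)$ and $f(z^y)\le4f(z)$. These $z$ contribute $O(\xi)\,\mathbb Ef^2$.
- The remaining $z$ have probability at most $2\mu'$ by (11). They contribute $O(m\xi\mu')=O(\xi)\,\mathbb Ef^2$.

Comparing with (13),
$$\ln(1/\mu')=O(\xi+m^{-6})\le m^{-0.1+o(1)}(\Gamma+1)^2,$$
which implies the lemma. ∎

### 4.3. Absorption

Fix $i\le k$, and now let $U$ be unconditioned. Let $\tilde S$ and $\tilde S^y$ be $S$ and $S^y$ reduced modulo $\operatorname{span}\phi(U)$. Let $\tilde P$ be the law of $\tilde S$ given $U$. For $y\in V_i$ put
$$w_y=\min(1,e^\Delta\Lambda_y),\qquad\lambda_y=\frac{\tilde P(\tilde S^y+\phi(y))}{\tilde P(\tilde S^y)} .$$

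Write $p=p_i$ and $\beta=\ln\frac{1-p}p$, so that $2\Delta\le\beta\le m$. If $y\in U$, then $\lambda_y=1$. Otherwise
$$\lambda_y=\frac{\tilde\Lambda_y+e^{-\beta}}{1+e^{-\beta}\tilde\Lambda_y},\tag{14}$$
where $\tilde\Lambda_y$ is the analogue of $\Lambda_y$ with $U$ erased. Given any $U\not\ni y$, we have $\mathbb E\tilde\Lambda_y\le1$. As noted after (10), we also have $\mathbb E\min(1,e^t\tilde\Lambda_y)\le\mu_{i+1}(t)$.

**Lemma 9.** *Put $a=\mu_i(\Delta)=\mathbb Ew_y$ and $b=\mu_{i+1}(-2\Delta)$. Averaging over $z$, $U$ and uniform $y\in V_i$,*
$$|\mathbb E\,w_y\ln\lambda_y|\le6m\sqrt{e^\Delta ab/\delta}+2me^\Delta b+o(a).$$

*Proof.* Let $n=|V_i|$ and
$$\zeta_y=\frac{\mathbb E[w_y(z_y-p)\mid S]}{p(1-p)} .$$
Since $w_y$ does not depend on $z_y$, we have $\mathbb E\zeta_y=0$. On the event $S=s$, write $P_0=P^y(s)$ and $P_1=P^y(s+\phi(y))$. Then
$$\zeta_y=\frac{\min(P_1,e^\Delta P_0)-\min(P_0,e^\Delta P_1)}{(1-p)P_0+pP_1}.$$
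The numerator has absolute value at most $e^\Delta P_0$, and each of its two terms sums over $s$ to $a$. Therefore
$$|\zeta_y|\le2e^\Delta,\qquad\mathbb E|\zeta_y|\le2a,\qquad\mathbb E|\zeta_y|z_y\le2e^\Delta\sum_s\min(P_0,pP_1)\le2e^\Delta b.\tag{15}$$
Put $Q=\sum_yv_y\zeta_y$. By (9) and (15), $\mathbb EQ^2\le8ne^\Delta a/\delta$.

Fix $U$, and let $\Phi(z)=\ln\tilde P(\tilde S)$. Write $\partial_y\Phi=\Phi|_{z_y=1}-\Phi|_{z_y=0}$, so that $\partial_y\Phi=\ln\lambda_y$. Since $\Phi$ is a function of $S$,
$$\mathbb E_z[\zeta_y\Phi]=\mathbb E_z[w_y\ln\lambda_y].$$
This vanishes for $y\in U$, while $v_y=1$ for $y\notin U$. So inserting the weights $v_y$ changes nothing:
$$\sum_y\mathbb E_z[w_y\ln\lambda_y]=\mathbb E_z[Q\Phi].\tag{16}$$

Split $\Phi=G-\beta\sum_{y\notin U}z_y$. The function $G$ does not depend on the coordinates in $U$. For $y\notin U$, (14) gives $0\le\partial_yG\le\min(2\beta,e^\beta\tilde\Lambda_y)$. By the Efron–Stein inequality and (7),
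$$\operatorname{Var}_zG\le4pn\beta^2\mu_{i+1}(\beta)\le4nm^2\mu_{i+1}(-\beta)\le4nm^2b .$$
Since $\mathbb E_zQ=0$, Cauchy–Schwarz gives $|\mathbb E\,QG|\le6nm\sqrt{e^\Delta ab/\delta}$.

For the other part, use $1_{y\notin U}=1-\delta+\delta v_y$ and average over $U$:
$$\mathbb E\Big[Q\sum_{y\notin U}z_y\Big]=\delta\sum_{y,y'}\mathbb E[v_yv_{y'}]\,\mathbb E[\zeta_yz_{y'}].$$
By (15), the diagonal terms total at most $2ne^\Delta b$ in absolute value.

For the off-diagonal terms, the weight $|z|$ exceeds $2pN$ with probability at most $e^{-pN/3}\le e^{-m^2/3}$. Since $a\ge e^{-3m}$, (15) gives $\mathbb E\,|\zeta_y|\,|z|\le5pNa$. By (8), these terms total at most $10np2^{ij}a$. This is $o(na/m)$, because $ij\le m^{0.7}$. Substituting in (16) proves the lemma. ∎

For $y\notin U$, (14) gives $\ln\lambda_y\le-1+(m+1)1_{\tilde\Lambda_y\ge1/3}$. Hence
$$\mathbb E\,w_y\ln\lambda_y\le-(1-\delta)a+3(m+1)\mu_{i+1}(0).$$
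Combining this with Lemma 9 yields
$$\mu_i(\Delta)=O\big(m\,\mu_{i+1}(0)+m^2\delta^{-1}e^\Delta\mu_{i+1}(-2\Delta)\big).\tag{17}$$

### 4.4. Proof of Theorem 1(b)

Put $L_i=\ln(1/\mu_i(\Delta))$. This sequence is nonincreasing, and $L_0\le3m$.

For $i\le k-2$, apply Lemma 8 at stage $i+1$, with $t=0$ and with $t=-2\Delta$. Using (7) in the second case,
$$\mu_{i+1}(0)\le\exp\big(1-L_{i+2}-m^{0.04}\sqrt{L_{i+2}}\big),$$
$$e^\Delta\mu_{i+1}(-2\Delta)\le\exp\big(1-L_{i+2}-m^{0.04}\sqrt{\Delta+L_{i+2}}\big).$$
Substitute these in (17). Since $m^{0.04}\sqrt\Delta$ is much larger than $j+\ln m$, we obtain
$$L_i\ge L_{i+2}+\tfrac12m^{0.04}\sqrt{L_{i+2}}-O(\ln m).$$

Suppose that $L_k\ge m^{-0.01}$. Then $L_i\ge L_{i+2}+m^{0.03}\sqrt{L_{i+2}}$ for all $i\le k-2$, and so
$$\sqrt{L_i}\ge\sqrt{L_{i+2}}+\tfrac13\min\big(m^{0.03},\sqrt{L_{i+2}}\big).$$
Going down from $i=k$, the quantity $\sqrt{L_i}$ reaches $m^{0.03}$ within $O(\ln m)$ steps. It then grows by at least $m^{0.03}/3$ per step. This gives $\sqrt{L_0}=\Omega(m^{0.52})$, contrary to $L_0\le3m$. Hence $\mu_k(\Delta)=1-o(1)$.

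Now apply Lemma 9 with $i=k$. Here $a=1-o(1)$, and $b\le e^{-2\Delta}$ by (7). So $\mathbb Ew_y\ln\lambda_y=o(1)$. Also $\mathbb E\lambda_y\le1+o(1)$ by (14). Therefore
$$0\le\mathbb E\,w_y(\lambda_y-1-\ln\lambda_y)\le o(1).$$
Since $w_y\to1$ in probability, it follows that $\lambda_y\to1$ in probability. We may therefore fix $U$ such that
$$\mathbb E_{y\in V_k}\sum_s\min\big(\tilde P(s),\tilde P(s+\phi(y))\big)\ge(1-p_k)\,\mathbb E_{y,z}\min(1,\lambda_y)=1-o(1).$$

Let $T\in\mathbb F_2^D$ be $\sum_{y\in V_k}z_y\phi(y)$ plus an independent uniform element of $\operatorname{span}\phi(B_k\cup U)$. Its overlaps under translation by $\phi(y)$ are the ones just displayed, and they equal $1$ for $y\in B_k$. Lemma 3 gives $H(T)\ge(1-o(1))D$. On the other hand, by (6),
$$H(T)\le Nh(p_k)+(k+1)D/m\le(1-\varepsilon+o(1))D .$$
This contradiction completes the proof. ∎
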